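\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Convex ancient curvature flows in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 35K55, 52A55}
\keywords{ancient solutions, curve shortening flow, mean curvature flow, hyperbolic space}

\begin{abstract}
We classify the convex ancient solutions of the curve shortening flow in the hyperbolic plane. The compact ones correspond bijectively to the nonzero finite nonatomic measures on the circle at infinity, the noncompact ones to nonatomic Radon measures on open arcs. In higher dimensions we classify the compact horoconvex ancient solutions of the mean curvature flow.
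\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The convex ancient solutions of the curve shortening flow are known in two of the three model planes. In $\R^2$ the compact ones are the shrinking circles and the Angenent ovals, by Daskalopoulos, Hamilton and Sesum \cite{DHS}. The noncompact ones are the lines and the grim reapers, by Bourni, Langford and Tinaglia \cite{BLT}. In the sphere there are only equators and shrinking circles, by Bryan and Louie \cite{BL}, and the same rigidity holds in higher dimensional spheres, cf.\ \cite{HS,BIS}.

In hyperbolic space the forward behavior of contracting flows has been studied in detail, cf.\ \cite{Gr,Hu} and recently \cite{LWZ}. The results on ancient solutions known to us concern solitons in $\Hy^2$, \cite{NT,WX}, and rigidity under curvature pinching, \cite{LXZ}. To our knowledge the classification has remained open, even for closed curves.

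In this paper we solve the problem in $\Hy^2$, and for compact horoconvex hypersurfaces in every dimension. The idea comes from the work of Scheuer \cite{Sch} on expanding flows $\dot x=F^{-p}\nu$, which extends that of Gerhardt \cite{Ge}. The curvature of a geodesic sphere tends to $1$ exponentially, so the spherical solutions differ from a motion with constant speed by a bounded amount. Used as barriers, they bound the oscillation of a graph, and the graph function minus a linear function of time converges, although the flow has no scaling symmetry. The limit need not be round, cf.\ \cite{HW}.

For a contracting flow the large hypersurfaces occur as $t\to-\infty$. The limit then becomes an initial value, and we show that it determines the solution. For horoconvex solutions the barrier argument of \cite{Sch} carries over. A general convex curve need not have bounded oscillation, but the same convergence holds after one integration, and the limit is a measure.

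Two definitions are needed for the statement.

\begin{defn}\label{sol}
Let $K_t\subsetneq\Hy^{n+1}$, $-\infty<t<T$, be closed convex sets with nonempty interior and connected boundary, either all compact or all noncompact. They form a \emph{convex ancient solution} if $\{(q,t)\colon q\in K_t\}$ is a closed smooth domain in $\Hy^{n+1}\times(-\infty,T)$, whose boundary is transversal to the time slices, and if $\partial K_t$ moves by
\begin{equation}\label{flow}
\dot x=-H\nu .
\end{equation}
Here $\nu$ is the outward normal and $H$ is the sum of the principal curvatures. A solution is identified with its restrictions to shorter time intervals.
\end{defn}

Let $\Sp^1$ be the circle at infinity and $\bar\Hy^2=\Hy^2\cup\Sp^1$.

\begin{defn}
A pair $(I,\mu)$ is \emph{admissible} if $I\subsetneq\Sp^1$ is empty, a point or a closed arc, and $\mu$ is a nonatomic Radon measure on $J=\Sp^1\setminus I$. If $I$ is empty or a point, we require $\mu\neq0$. We set
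\begin{equation}
T(I,\mu)=\begin{cases}\log\frac{\mu(J)}{2\pi},& I=\emptyset,\\ \log\frac{\mu(J)}{\pi},& I\text{ a point},\\ \infty,& I\text{ an arc}.\end{cases}
\end{equation}
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
(1) Let $(K_t)$ be a convex ancient solution in $\Hy^2$. Then the set $I$ of ideal points of $K_t$ does not depend on $t$. There is a measure $\mu$ such that $(I,\mu)$ is admissible and
\begin{equation}\label{mu}
\lim_{t\to-\infty}e^t\int_{K_t}\varphi\,dA=\int\varphi\,d\mu\qquad\forall\varphi\in C^0_c(\bar\Hy^2\setminus I).
\end{equation}

(2) Every admissible pair belongs to exactly one convex ancient solution. Its maximal interval of existence is $(-\infty,T(I,\mu))$.

(3) The interior of $\bigcup_tK_t$ is the interior of the convex hull of $I\cup\supp\mu$.
\end{thm}

No curvature bound is assumed. The shrinking circles correspond to the multiples of the visual measures, and the geodesics to $\mu=0$.

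For $n\geq2$ we consider \emph{horoconvex} solutions, i.e.\ those whose principal curvatures are at least $1$. Let $(r,\eta)$ be polar coordinates around a point $o$. We use the Busemann functions and the horospherical support function, cf.\ \cite{ACW},
\begin{equation}
b_\xi(r,\eta)=\log(\cosh r-\xi\cdot\eta\,\sinh r),\qquad u_K(\xi)=\max_Kb_\xi,\qquad\xi\in\Sp^n.
\end{equation}
Let $\mathcal C$ be the set of real valued functions on $\Sp^n$ of the form
\begin{equation}\label{class}
f(\xi)=\log\max_{p\in P}\,(|p|-p\cdot\xi),\qquad P\subset\R^{n+1}\text{ compact}.
\end{equation}

\begin{thm}\label{main2}
Let $n\geq2$. For every compact horoconvex ancient solution in $\Hy^{n+1}$ the functions $u_{K_t}+nt$ converge uniformly, as $t\to-\infty$, to some $f\in\mathcal C$. Every $f\in\mathcal C$ belongs to exactly one such solution.
\end{thm}

For instance, distinct closed sets $P\subset\Sp^n$ with at least two points yield distinct solutions, since then $-P=\{f=\log2\}$. We do not classify the solutions that are merely convex when $n\geq2$.

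Theorem \ref{main} has a parallel in the theory of Ricci flows starting from nonatomic measures, due to Topping and Yin \cite{TY}. The tangent angle has been used as the flux of the enclosed area for graphs in $\R^2$ by Daskalopoulos and Saez \cite{DS} and by Sobnack and Topping \cite{ST}. Lemma \ref{retract} is close in spirit to the delayed regularity of \cite{ST}.

\section{Setting and general facts}

Since $H\geq0$, the sets $K_t$ are decreasing in $t$. We freely use the comparison principle between two solutions, one of which is compact.

A sphere of radius $R$ at time $t_0$ has radius $\Theta$ at time $t\geq t_0$, where
\[
\cosh\Theta=e^{-n(t-t_0)}\cosh R.
\]
Thus
\begin{equation}\label{up}
\Theta\leq R-n(t-t_0).
\end{equation}
If $e^{R-n(t-t_0)}\geq2$, then the sphere still exists at time $t$, and
\begin{equation}\label{low}
e^{\Theta}\geq 2\cosh\Theta-1\geq e^{R-n(t-t_0)}-1.
\end{equation}
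The horoball $\{b_\xi\leq c\}$ evolves into $\{b_\xi\leq c-n(t-t_0)\}$.

A compact horoconvex set $K$ is the intersection of the horoballs $\{b_\xi\leq u_K(\xi)\}$. If $B(q,R)$ is a largest ball in $K$, then
\begin{equation}\label{BM}
K\subset B(q,R+\log2),
\end{equation}
by Borisenko and Miquel \cite{BM}.

Closed strictly convex curves in $\Hy^2$ remain strictly convex and stay smooth until they contract to a point, \cite{Gr}. For $n\geq2$, closed hypersurfaces with principal curvatures larger than $1$ stay smooth until they contract to a point, \cite{Hu}. Horoconvexity is preserved, cf.\ \cite{CM}. This follows from the maximum principle for tensors, since
\[
(\partial_t-\Delta)h^i_j=(|A|^2+n)h^i_j-2H\delta^i_j,\qquad |A|^2+n-2H\geq0 .
\]

If $o$ is an interior point of a closed convex set, the set is described by its radial function $r\colon\Sp^n\to(0,\infty]$. This function is continuous, as one sees in the Klein model. It is infinite precisely in the directions of the ideal points of the set.

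\begin{lem}\label{comp}
Let $(K^j_t)$ be convex solutions of \eqref{flow} on $[t_j,t_1]$, $t_j\to-\infty$, which contain $B(o,\delta)$. Let $J\subset\Sp^n$ be open, and suppose that the radial functions are locally uniformly bounded on $J\times(-\infty,t_1]$. Then a subsequence of these functions converges locally smoothly on $J\times(-\infty,t_1)$.
\end{lem}

\begin{proof}
The tangent hyperplane at a boundary point has distance at least $\delta$ from $o$. This means $\sinh r\,\langle\partial_r,\nu\rangle\geq\sinh\delta$, so the gradients are locally uniformly bounded. The radial functions therefore solve a quasilinear equation with smooth coefficients, which is locally uniformly parabolic. The interior H\"older estimate for the gradient, \cite[Ch.~VI]{LSU}, and the Schauder estimates imply the claim.
\end{proof}

Now let $n=1$, and write $\kappa=H$. Let $x$ be the polar angle around $o$. For a radial graph define
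\begin{equation}
v=\cosh r,\qquad\theta=\arctan\frac{r_x}{\sinh r}=\arctan\frac{v_x}{v^2-1}.
\end{equation}
The area element of $\Hy^2$ is $dv\,dx$, and Liouville's formula for the geodesic curvature reads
\begin{equation}\label{kappa}
\kappa\,ds=(v-\theta_x)\,dx .
\end{equation}
The flow sweeps out area at the rate $v_t\,dx=-\kappa\,ds$. Hence \eqref{flow} is equivalent to
\begin{equation}\label{law}
(e^tv)_t=(e^t\theta)_x .
\end{equation}

\section{The measure at infinity}

In this section $(K_t)$ is a convex ancient solution in $\Hy^2$.

\subsection*{The ideal points}

\begin{lem}
The set $I$ of ideal points of $K_t$ is empty, a point or a closed arc different from $\Sp^1$. It does not depend on $t$.
\end{lem}

\begin{proof}
Denote this set by $I_t$. The curve $\partial K_t$ is a radial graph over $\Sp^1\setminus I_t$ and is connected, which gives the first claim. The sets $I_t$ are decreasing, and they are either all empty or all nonempty. So it suffices to show that $I_t=I_{t_0}$ for $t>t_0$ whenever $I_{t_0}$ is an arc.

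In this case $K_{t_0}$ contains the half-plane over $I_{t_0}$. Let $\xi$ be an interior point of the arc. Then $K_{t_0}$ contains balls of any given radius whose centers tend to $\xi$. If the radius is large, these centers lie in $K_t$ by \eqref{low}. Thus $\xi\in I_t$, and $I_t=I_{t_0}$ because $I_t$ is closed.
\end{proof}

\subsection*{Convergence of the rescaled graphs}

Fix $t_1<T$ and a ball $B(o,\delta)\subset K_{t_1}$. Rays from $o$ meet the curves transversally, so $v$ is a smooth function on $J\times(-\infty,t_1]$, and $v\geq\cosh\delta$. We identify $J$ with an interval $(a,b)$. If $I=\emptyset$, we lift to $(a,b)=\R$.

\begin{prop}\label{trace}
There are a smooth function $U$ on $(a,b)\times(-\infty,t_1]$ and a continuous nondecreasing function $F$ on $(a,b)$ such that
\begin{equation}\label{U}
U_x=e^tv,\qquad U(x,t)=F(x)+\int_{-\infty}^te^s\theta(x,s)\,ds .
\end{equation}
The measure $\mu=dF$ is a nonatomic Radon measure on $J$ and satisfies \eqref{mu}. In particular it does not depend on $o$.
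\end{prop}

\begin{proof}
By \eqref{law} there exists $U$ with $U_x=e^tv$ and $U_t=e^t\theta$. Since $|\theta|<\pi/2$, the increasing functions $U(\cdot,t)$ converge uniformly as $t\to-\infty$. Their limit $F$ is continuous and nondecreasing, and $e^tv\,dx\to dF$ weakly on compact subarcs of $J$.

Let $\varphi\in C^0_c(\bar\Hy^2\setminus I)$. Compact subsets of $\Hy^2$ do not contribute to the limit in \eqref{mu}. Outside a large ball, $\varphi$ is supported in the sector over a compact subarc of $J$, and it is uniformly close to its boundary values. Since the area element is $dv\,dx$, we obtain \eqref{mu}.
\end{proof}

\begin{lem}\label{ends}
Let $I\neq\emptyset$. If $F$ is bounded near $b$, then for every $t\leq t_1$
\[
\lim_{x\to b}\theta(x,t)=\frac\pi2 .
\]
If $F$ is bounded near $a$, then $\theta(x,t)\to-\pi/2$ as $x\to a$.
\end{lem}

\begin{proof}
By \eqref{U} the function $v(\cdot,t)$ is integrable near $b$. By \eqref{kappa} and convexity, $\theta-\int v\,dx$ is nonincreasing. Hence $\theta$ has a limit at $b$. Define $\omega>0$ by $v=\coth\omega$. Then $\omega_x=-\tan\theta$, and $\omega\to0$ as $x\to b$, because $b\in I$.

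If the limit of $\theta$ were smaller than $\pi/2$, we would have $\omega\leq c(b-x)$ near $b$. Then $v\geq1/\omega$ would not be integrable. The other end is treated by reflection.
\end{proof}

\begin{cor}\label{area}
Suppose $\mu(J)<\infty$. Then for all $t<T$
\begin{equation}
|K_t|=\begin{cases}e^{-t}\mu(J)-2\pi,&I=\emptyset,\\ e^{-t}\mu(J)-\pi,&I\text{ a point}.\end{cases}
\end{equation}
In every case $(I,\mu)$ is admissible and $T\leq T(I,\mu)$.
\end{cor}

\begin{proof}
In both cases $|K_t|=\int_Jv\,dx-2\pi$. By \eqref{U}, the integral equals $e^{-t}\mu(J)$ if $I=\emptyset$. If $I$ is a point, it equals $e^{-t}\mu(J)+\pi$, by Lemma \ref{ends} and dominated convergence. The remaining claims follow from $|K_t|>0$.
\end{proof}

This proves part (1) of Theorem \ref{main}.

\section{Uniqueness}

\begin{prop}\label{uniq}
Let $(K^1_t)$ and $(K^2_t)$ be convex ancient solutions in $\Hy^2$ with the same pair $(I,\mu)$. If $K^1_{t_1}\cap K^2_{t_1}$ contains a ball $B(o,\delta)$, then $K^1_t=K^2_t$ for all $t\leq t_1$.
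\end{prop}

\begin{proof}
Use polar coordinates around $o$ for both solutions, and normalize $U_1$ and $U_2$ to have the same limit $F$. Then
\begin{equation}\label{W}
W:=U_1-U_2=\int_{-\infty}^te^s(\theta_1-\theta_2)\,ds,\qquad|W|\leq\pi e^t .
\end{equation}
Let $\chi(y)=\sqrt{1+y^2}$, so that $|\chi'|\leq1$ and $0<\chi''\leq1$. Set
\begin{equation}
Z=W-\e\chi(U_2)-\e Le^t,
\end{equation}
where $L>0$ will be chosen independently of the small number $\e>0$. Suppose that $Z$ is positive somewhere in $(a,b)\times(-\infty,t_1]$.

(i) We first show that $Z$ attains its supremum. By \eqref{W} and $\chi\geq1$, we have $Z<0$ when $t$ is very negative. At an end of $(a,b)$ where $F$ is unbounded, $\chi(U_2)\to\infty$ uniformly in $t\leq t_1$. This covers both ends if $I=\emptyset$. At an end where $F$ is bounded, Lemma \ref{ends} and dominated convergence give
\[
\sup_{t\leq t_1}|W(x,t)|\leq\int_{-\infty}^{t_1}e^s|\theta_1-\theta_2|(x,s)\,ds\to0 .
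\]
Thus $Z<0$ near both ends, and the supremum is attained.

(ii) At a maximum point we have $Z_x=0$ and $Z_{xx}\leq0$. With $\lambda=1+\e\chi'(U_2)$, this means
\begin{equation}
v_1=\lambda v_2,\qquad(v_1)_x\leq\lambda(v_2)_x+\e e^tv_2^2 .
\end{equation}
Dividing the inequality by $v_1^2-1$, we obtain
\begin{equation}
\tan\theta_1\leq\Lambda\tan\theta_2+\frac{\e e^tv_2^2}{v_1^2-1},
\end{equation}
where
\[
\Lambda=\lambda\,\frac{v_2^2-1}{v_1^2-1}=1+(1-\lambda)\frac{\lambda v_2^2+1}{v_1^2-1}.
\]
Since $v_1\geq\cosh\delta$, both $|\Lambda-1|$ and the last term in the inequality are at most $c\e$, with $c=c(\delta,t_1)$. Furthermore
\[
|\arctan(\Lambda y)-\arctan y|\leq\tfrac12|\log\Lambda|\qquad\forall y\in\R .
\]
Hence $\theta_1-\theta_2\leq c\e$ for small $\e$, after enlarging $c$. At the maximum point we conclude
\begin{equation}
0\leq Z_t=e^t\big(\theta_1-\theta_2-\e\chi'\theta_2-\e L\big)\leq\e e^t\Big(c+\frac\pi2-L\Big).
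\end{equation}
This is a contradiction if $L>c+\pi/2$.

Thus $Z\leq0$, and $\e\to0$ yields $W\leq0$. By symmetry $W=0$, and differentiation gives $v_1=v_2$.
\end{proof}

\begin{cor}\label{uniq2}
Two convex ancient solutions in $\Hy^2$ with the same pair $(I,\mu)$ agree as long as both exist.
\end{cor}

\begin{proof}
Since $(I,\mu)$ is admissible, the set $I\cup\supp\mu$ is infinite. So its convex hull has nonempty interior $\Omega$. By \eqref{mu}, the convex set $\bigcup_tK^i_t$ accumulates at every point of $I\cup\supp\mu$. Therefore
\begin{equation}\label{hull}
\Omega\subset\bigcup_tK^i_t,\qquad i=1,2.
\end{equation}
A small triangle in $\Omega$ is thus contained in both solutions for very negative $t$, and Proposition \ref{uniq} shows that they agree for these times.

Suppose they agree up to a time $t_*$ at which both exist. Then they contain a common ball up to a slightly later time, and the proposition applies again. Since agreement is a closed condition in $t$, the claim follows.
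\end{proof}

\section{Existence}

\subsection*{Area estimates}

Let $(K_t)_{t\geq t_0}$ be a compact strictly convex solution in $\Hy^2$, extended by $K_t=\emptyset$ after its extinction. For a closed half-plane $E$ set
\[
A(t)=|K_t\cap E|.
\]
This function is locally Lipschitz, and $-A'=\int_{\partial K_t\cap E}\kappa\,ds$ almost everywhere.

\begin{lem}\label{half}
The function $e^tA$ is nonincreasing and $e^t(A+2\pi)$ is nondecreasing. In particular
\begin{equation}\label{halfest}
e^{t_0}A(t_0)-2\pi e^t\leq e^tA(t)\leq e^{t_0}A(t_0).
\end{equation}
\end{lem}

\begin{proof}
Suppose $\partial E$ meets the interior of $K_t$, and let $\alpha,\beta\in(0,\pi)$ be the interior angles of $K_t\cap E$. The Gau\ss--Bonnet theorem gives
\begin{equation}\label{GB}
\int_{\partial K_t\cap E}\kappa\,ds=A+\alpha+\beta .
\end{equation}
If $K_t\subset E$ has interior points, the integral equals $A+2\pi$. In the remaining case both the integral and $A$ vanish. Hence $A\leq-A'\leq A+2\pi$.
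\end{proof}

\begin{lem}\label{retract}
Let $t\geq t_0+1$ and $A(t-1)<\pi/2$. Then $K_t$ contains no point of $E$ whose distance from $\partial E$ is at least $1$.
\end{lem}

\begin{proof}
Suppose $q$ is such a point. Then $q\in K_s$ for all $s\in[t-1,t]$. If $K_s\not\subset E$, the set $K_s\cap E$ contains the triangle spanned by $q$ and the chord $K_s\cap\partial E$. The angle $\gamma$ of this triangle at $q$ is at most twice the angle of parallelism, so
\[
\gamma\leq2\arcsin\frac1{\cosh1}<\frac\pi2 .
\]
The area of the triangle and its two other angles add up to $\pi-\gamma$. Hence the right hand side of \eqref{GB} is at least $\pi/2$. If $K_s\subset E$, the integral is at least $2\pi$. Thus $A'\leq-\pi/2$ on $[t-1,t]$, which is impossible.
\end{proof}

\subsection*{Construction of the solution}

Let $(I,\mu)$ be admissible. We call a half-plane $E$ \emph{regular} if its closed ideal arc lies in $J$, and we write $\mu(E)$ for the measure of this arc.

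\begin{prop}\label{exist}
There is a convex ancient solution on $(-\infty,T(I,\mu))$ with the pair $(I,\mu)$. For every regular half-plane it satisfies
\begin{equation}\label{lim}
\mu(E)-2\pi e^t\leq e^t|K_t\cap E|\leq\mu(E).
\end{equation}
\end{prop}

\begin{proof}
(i) \emph{Approximation.} Fix polar coordinates. Choose smooth positive functions $f_j$ on $\Sp^1$ such that $f_j\,dx\to\mu$ weakly on compact subarcs of $J$, and such that $\int_Vf_j\,dx\to\infty$ for every open set $V$ meeting $I$. Define
\[
K^j_{t_j}=\{\cosh r\leq e^{-t_j}f_j(x)\}.
\]
For fixed $j$ we have $\theta_x\to0$ as $t_j\to-\infty$, so this set becomes strictly convex by \eqref{kappa}. At the same time the measure $m_j=e^{t_j}dA|_{K^j_{t_j}}$ tends weakly to $f_j\,dx$ on $\bar\Hy^2$. Since $\mu$ has no atoms, we can choose $t_j\to-\infty$ so fast that
\begin{equation}\label{mj}
m_j(E)\to\begin{cases}\mu(E),&E\text{ regular},\\ \infty,&\text{the open ideal arc of }E\text{ meets }I.\end{cases}
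\end{equation}
Let $(K^j_t)_{t\geq t_j}$ be the solutions with these initial values.

(ii) \emph{The ideal points.} Let $\xi\in J$ and $t\in\R$. Since $\mu(\{\xi\})=0$, there is a regular half-plane $E$ with $\xi$ in its open ideal arc and $e^{1-t}\mu(E)<\pi/2$. By \eqref{halfest}, \eqref{mj} and Lemma \ref{retract}, the sets $K^j_t$ avoid a fixed neighborhood of $\xi$ in $\bar\Hy^2$ for large $j$.

If $\xi\in I$, then \eqref{halfest} and \eqref{mj} show that $K^j_t$ meets any given neighborhood of $\xi$ for large $j$.

Now apply Blaschke's selection theorem in the Klein model. Along a subsequence, $K^j_t$ converges for every rational $t$ to a compact convex subset $\bar K_t\subset\bar\Hy^2$, possibly empty. We have just shown that
\begin{equation}\label{ideal}
\bar K_t\cap\Sp^1=I .
\end{equation}
Set $K_t=\bar K_t\cap\Hy^2$. For regular $E$, the sets $K^j_t\cap E$ stay in a compact subset of $\Hy^2$, so their areas converge. Thus \eqref{lim} and the monotonicity statements of Lemma \ref{half} hold for $K_t\cap E$ at rational times.

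(iii) \emph{Smooth convergence.} Let $T_*$ be the supremum of the rational $t$ for which $K_t$ has interior points. If $I$ is an arc, then $T_*=\infty$ by \eqref{ideal}. Otherwise $\mu\neq0$, and $T_*>-\infty$ by \eqref{lim}.

Let $t_1<T_*$ be rational. By convexity, the sets $K^j_{t_1}$ contain a fixed ball for large $j$. By (ii), the radial functions around its center are locally uniformly bounded on $J\times(-\infty,t_1]$. Lemma \ref{comp} provides a smooth limit, which extends the family $(K_t)$ to all real $t<t_1$.

By \eqref{ideal} and the monotonicity in $t$, the limiting radial function tends to infinity as $x$ approaches $I$, locally uniformly in $t$. Letting $t_1\to T_*$, we obtain a convex ancient solution on $(-\infty,T_*)$ with ideal set $I$. It satisfies \eqref{lim} for all $t<T_*$ by continuity. Letting $t\to-\infty$ in \eqref{lim}, we see that its measure is $\mu$.

(iv) \emph{The maximal time.} Suppose $T_*<T(I,\mu)$. Then $I$ has at most one point. For regular $E$ the function $e^t(|K_t\cap E|+2\pi)$ is nondecreasing, and $|K_t\cap E|=0$ for rational $t>T_*$. Hence
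\begin{equation}\label{van}
|K_t\cap E|\to0\qquad\text{as }t\uparrow T_* .
\end{equation}
If $\mu(J)=\infty$, this contradicts \eqref{lim} for a suitable $E$.

If $\mu(J)<\infty$, then by Corollary \ref{area} the areas $|K_t|$ are finite and have a positive limit as $t\uparrow T_*$. So $\bigcap_{t<T_*}K_t$ has positive area. Since countably many regular half-planes cover $\Hy^2$, this again contradicts \eqref{van}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) was proved in Section 3. Part (2) follows from Corollaries \ref{area} and \ref{uniq2} and Proposition \ref{exist}. One inclusion in (3) is \eqref{hull}. For the other, \eqref{lim} shows that the interior of $K_t$ misses every regular half-plane with $\mu(E)=0$. These half-planes cover the complement of the closed convex hull of $I\cup\supp\mu$.
\end{proof}

\begin{cor}
Let $g$ be an isometry of $\Hy^2$ and $s\in\R$. A convex ancient solution satisfies $gK_t=K_{t-s}$ if and only if $gI=I$ and $g_*\mu=e^s\mu$. In particular there are eternal convex solutions which are periodic up to isometry, but are not solitons.
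\end{cor}

\begin{proof}
By \eqref{mu}, the solutions $(gK_t)$ and $(K_{t-s})$ have the pairs $(gI,g_*\mu)$ and $(I,e^s\mu)$. So the first claim follows from uniqueness.

In the upper half-plane take $J=(0,\infty)$. Let $\mu$ be the standard Cantor measure, extended to $J$ by $\mu(3B)=2\mu(B)$. For $g(z)=3z$ we obtain $gK_t=K_{t+\log2}$. If this solution moved by a one-parameter group of isometries, the group would be nontrivial and would preserve $J$. So it would consist of all dilations. But $\supp\mu$ is not invariant under all dilations.
\end{proof}

\section{Horoconvex solutions in higher dimensions}

\subsection*{$C^0$-estimates}

Let $(K_t)$ be a compact horoconvex ancient solution in $\Hy^{n+1}$. We begin with the counterpart of the oscillation bound in \cite[Section 3]{Sch}.

\begin{lem}\label{osc}
There exists $c$ such that, for all very negative $t$,
\begin{equation}
B(o,-nt-c)\subset K_t\subset B(o,-nt+c).
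\end{equation}
\end{lem}

\begin{proof}
A change of $o$ only affects $c$, so we may assume $o\in K_{t_1}$ for some $t_1<T$. For $t<t_1$ let $B(q_t,R_t)$ be a largest ball in $K_t$, and set $d=R_t-n(t_1-t)$.

Let this ball evolve until time $t_1$. By \eqref{low}, either $e^d<2$, or $K_{t_1}$ contains a ball of radius $\log(e^d-1)$. Thus $d\leq c$.

By \eqref{BM} and \eqref{up} we also have $K_{t_1}\subset B(q_t,d+\log2)$. Hence
\[
0\leq\operatorname{dist}(o,q_t)\leq d+\log2 .
\]
So $R_t+nt$ and $\operatorname{dist}(o,q_t)$ are bounded, and \eqref{BM} implies the claim.
\end{proof}

\begin{prop}\label{conv}
As $t\to-\infty$, the functions $u_{K_t}+nt$ converge uniformly to some $f\in\mathcal C$, and $f$ determines the solution.
\end{prop}

\begin{proof}
Comparison with horoballs shows that $u_{K_t}+nt$ is nonincreasing in $t$. It is bounded for very negative $t$ by Lemma \ref{osc}. The compact sets
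\[
P_t=\{e^{nt}\sinh r\,\eta\colon(r,\eta)\in K_t\}\subset\R^{n+1}
\]
are uniformly bounded for these $t$. Since $0<\cosh r-\sinh r\leq1$, we have
\begin{equation}
0\leq e^{u_{K_t}(\xi)+nt}-\max_{p\in P_t}(|p|-p\cdot\xi)\leq e^{nt}.
\end{equation}
Along a sequence $t\to-\infty$ the sets $P_t$ converge in the Hausdorff distance to a compact set $P$. Together with the monotonicity, this gives uniform convergence to a function of the form \eqref{class}.

Suppose two solutions have the same limit, and let $s>0$. For all very negative $t$ we have $u_{K^1_t}<u_{K^2_{t-s}}$, and hence $K^1_t\subset K^2_{t-s}$ by horoconvexity. The comparison principle preserves this inclusion. Letting $s\to0$ and exchanging the two solutions, we obtain equality.
\end{proof}

\subsection*{Construction of the solution}

The next proposition completes the proof of Theorem \ref{main2}.

\begin{prop}
Every $f\in\mathcal C$ is the limit belonging to a compact horoconvex ancient solution.
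\end{prop}

\begin{proof}
(i) Let $t_j\to-\infty$, and consider the compact sets
\[
L_j=\{q\colon b_\xi(q)\leq f(\xi)-nt_j\ \ \forall\xi\in\Sp^n\}.
\]
To smooth them, let $d\xi$ be the uniform probability measure on $\Sp^n$ and define
\[
\Psi_N=\Big(\int_{\Sp^n}e^{N(b_\xi-f(\xi))}\,d\xi\Big)^{1/N},\qquad N\geq1.
\]
With $\bar g$ the hyperbolic metric, we have $\nabla^2e^{b_\xi}=e^{b_\xi}\bar g$ and $|\nabla b_\xi|=1$. The Cauchy--Schwarz inequality therefore yields
\[
\nabla^2\Psi_N\geq\Psi_N\,\bar g,\qquad|\nabla\Psi_N|<\Psi_N .
\]
As $N\to\infty$, the convex sets $\{\Psi_N\leq e^{-nt_j}\}$ decrease to $L_j$. For large $j$ they contain $o$ with $\Psi_N(o)<e^{-nt_j}$. So their boundaries are smooth, with principal curvatures larger than $1$.

Let $K^j_{t_j}$ be one of these sets which lies within distance $1/j$ of $L_j$, and let $(K^j_t)$ be its evolution. Comparison with horoballs gives
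\begin{equation}\label{upper}
u_{K^j_t}+nt\leq f+\frac1j .
\end{equation}

(ii) For the lower bound let $c=\min e^f>0$, let $p\in P$ and let $0<\e<1$. The function
\[
\ell(\xi)=(1-\e)(|p|-p\cdot\xi)+\e c
\]
satisfies $\ell\leq e^f$. It has the form $\ell_0-w\cdot\xi$ with $\ell_0-|w|=\e c$. Hence there is a point $q\in\Hy^{n+1}$ such that
\[
\ell(\xi)=\beta e^{b_\xi(q)},\qquad\beta=\sqrt{\ell_0^2-|w|^2}\geq\e c .
\]
The maximum of $b_\xi$ on $B(q,R)$ is $b_\xi(q)+R$. Thus $B(q,\log\beta-nt_j)\subset L_j$.

Let $t\geq t_j$ and $\e ce^{-nt}\geq2$. By \eqref{low}, the solution $K^j$ still exists at time $t$ and contains $B(q,\log(\beta e^{-nt}-1))$. Therefore
\[
e^{u_{K^j_t}(\xi)+nt}\geq\ell(\xi)\Big(1-\frac{e^{nt}}{\e c}\Big).
\]
Choose $\e=e^{nt/2}$ and take the maximum over $p\in P$. We obtain a time $t_1$, independent of $j$, such that
\begin{equation}\label{lower}
e^{u_{K^j_t}+nt}\geq\big(1-e^{nt/2}\big)\big(1-c^{-1}e^{nt/2}\big)e^f\qquad\forall t\in[t_j,t_1].
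\end{equation}

(iii) After decreasing $t_1$, the estimate \eqref{lower} gives $u_{K^j_t}\geq1$. So the horoconvex sets $K^j_t$ contain $B(o,1)$ for $t\leq t_1$. By \eqref{upper} they are bounded, locally uniformly in $t$. Lemma \ref{comp}, with $J=\Sp^n$, provides a compact horoconvex ancient solution. The estimates \eqref{upper} and \eqref{lower} pass to this solution and show that $u_{K_t}+nt\to f$.
\end{proof}

\end{document}
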